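# Approximating Multicut in Minor-Free Graphs: The Dependency on the Demand Pattern

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Multicut, we are given a weighted graph $G$ and a demand graph $H$ on a set of terminals, and we must separate all pairs adjacent in $H$ as cheaply as possible. Focke, Hörsch, Li, and Marx determined how the pattern $H$ affects exact algorithms on embedded graphs with few terminals. We study the same question for approximation, with any number of terminals and any fixed excluded minor.

We give a deterministic polynomial-time approximation scheme (PTAS) for every class of demand graphs that excludes a matching, a half graph, and a threshold graph as induced subgraphs. This covers Multiway Cut, its version with arbitrarily many groups of terminals, and every projection-closed class that omits a threshold graph. For hereditary edge-stable classes the classification is complete: unless P = NP, a PTAS exists exactly when induced matchings have bounded size.

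The main tool holds in all graphs. If the maximal independent sets of $H$ have bounded Littlestone dimension, then every vertex can be restricted to a constant-size list of labels at a loss of $1+\varepsilon$.

## 1 Introduction

We consider the following problem.

> **Multicut**
> **Input:** A graph $G$ with nonnegative rational edge weights $w$, and a demand graph $H$ on a set $T\subseteq V(G)$ of terminals.
> **Output:** A minimum-weight edge set whose removal disconnects $u$ from $v$ for every $uv\in E(H)$.

We write $n=|V(G)|$ and $t=|T|$, and denote the optimum by $\mathrm{OPT}$. For a graph class $\mathcal H$, the problem Multicut($\mathcal H$) allows only $H\in\mathcal H$. Complete demand graphs give Multiway Cut. Complete multipartite demand graphs give Group Multiway Cut, where several groups of terminals must be separated from each other.

Multiway Cut is NP-hard for three terminals, and on planar graphs when $t$ is unbounded [12]. On graphs of Euler genus $g$, Colin de Verdière [11] solved Multicut in time $f(g,t)n^{O(\sqrt{g^2+gt+t})}$. Focke, Hörsch, Li, and Marx [13] classified the exponent according to the demand pattern. Their quantitative lower bounds assume the Exponential Time Hypothesis, which has since been refuted (see [19]). The lower bound in this paper needs only P ≠ NP.

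These algorithms are polynomial only for fixed $t$. The same holds for the near-linear approximation scheme on surfaces [9]. When $t$ is unbounded, the pattern decides whether an approximation scheme exists at all. Multicut is APX-hard even on stars [14], while Multiway Cut has a PTAS on planar graphs by Bateni, Hajiaghayi, Klein, and Mathieu [5].

Chekuri and Madan gave a constant-factor approximation for a wide range of patterns. They view the maximal independent sets of $H$ as labels and apply the labeling algorithm of Kleinberg and Tardos [15].

**Theorem 1.1 (Balas and Yu [4]; Chekuri and Madan [8]).** *If $H$ has no induced matching with $p$ edges, then it has $t^{O(p)}$ maximal independent sets, and these can be listed in time $t^{O(p)}$. Moreover, Multicut has a $2$-approximation for such $H$, running in polynomial time for fixed $p$.*

On the side of $G$, a line of work [10, 7] recently led to the following embedding.

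**Theorem 1.2 (Le [16]).** *Every $K_h$-minor-free graph with edge lengths embeds stochastically, with expected distortion $1+\varepsilon$, into graphs of treewidth $O_h(\varepsilon^{-1}\log n)$.*

Such embeddings transfer from distances to cuts [21, 3]. Dynamic programming over $k$ labels then gives an approximation scheme with running time $k^{O_h(\varepsilon^{-1}\log n)}n^{O(1)}$. This is polynomial when $k$ is constant. For Multiway Cut, however, $k=t$.

### 1.1 Our Contributions

We address the following question.

> For which demand patterns does Multicut have a PTAS on minor-free graphs when the number of terminals is unbounded?

Three graphs on the vertices $a_1,\dots,a_p,b_1,\dots,b_p$ appear in our answer. In each of them, $\{a_1,\dots,a_p\}$ is independent.

- The *matching* $M_p$ has the edges $a_ib_i$.
- The *half graph* $B_p$ has the edges $a_ib_j$ with $i\ge j$.
- The graph $\Theta_p$ arises from $B_p$ by making $\{b_1,\dots,b_p\}$ a clique. The *threshold graphs* are the induced subgraphs of the graphs $\Theta_p$.

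A class is *hereditary* if it is closed under induced subgraphs.

**Theorem 1.3.** *Let $\mathcal H$ be hereditary and let $h\ge3$ be fixed. The following holds for Multicut($\mathcal H$) on $K_h$-minor-free graphs.*

1. *If, for some $p$, the class contains none of $M_p,B_p,\Theta_p$, then there is a deterministic PTAS.*
2. *If the class omits some $M_p$, then there is a $(1+\varepsilon)$-approximation with running time $n^{O(\varepsilon^{-1}\log n)}$.*
3. *If the class contains every $M_p$, then the problem is APX-hard, even on unweighted trees.*

The new result is the first item. The other two follow from known techniques and complete the picture.

The first item applies to Multiway Cut and Group Multiway Cut. To our knowledge, no PTAS for either problem with an unbounded number of groups has been published for minor-free graphs. It also applies when the complement of $H$ has no $K_{s,s}$ subgraph for a fixed $s$. In that case we must separate all pairs of terminals except for an arbitrary sparse set of exempt pairs.

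A class is *edge-stable* if, for some $p$, none of its graphs has vertices $a_1,\dots,a_p,b_1,\dots,b_p$ such that $a_ib_j$ is an edge exactly when $i\ge j$. For these classes we obtain a dichotomy.

**Corollary 1.4.** *Let $\mathcal H$ be hereditary and edge-stable, let $h\ge3$, and assume P ≠ NP. Then Multicut($\mathcal H$) has a PTAS on $K_h$-minor-free graphs if and only if $\mathcal H$ omits some $M_p$.*

The main classification in [13] concerns *projection-closed* classes, which are closed under deleting vertices and identifying nonadjacent vertices. For these, one forbidden graph suffices.

**Corollary 1.5.** *Let $\mathcal H$ be projection-closed. On every proper minor-closed class, Multicut($\mathcal H$) has a PTAS if $\mathcal H$ omits some threshold graph. It has a quasi-polynomial approximation scheme if $\mathcal H$ omits any graph at all.*

The classification is not complete for all hereditary classes. If a class omits a matching but contains all half graphs or all threshold graphs, we obtain only quasi-polynomial time. We leave open whether every such class has a PTAS.

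### 1.2 Our Techniques

#### Algorithmic Results

A *labeling* is a map $f$ on $V(G)$. Its *cost* $w(f)$ is the weight of the edges whose ends receive different values. An independent set $F$ of $H$ *fits* a vertex $v$ if $v\notin T$ or $v\in F$. A labeling is *feasible* if each $f(v)$ is an independent set fitting $v$.

The edges cut by a feasible labeling form a multicut. Conversely, given a multicut, label each remaining component by a maximal independent set containing its terminals. This labeling costs no more than the multicut. Thus $\mathrm{OPT}$ is the minimum cost of a feasible labeling [8].

Let $\mathcal L$ be the family of maximal independent sets of $H$. For $\mathcal C\subseteq\mathcal L$ and $y\in T$, put $\mathcal C^y=\{F\in\mathcal C:y\in F\}$. The *Littlestone dimension* [17] is defined recursively:

- $\dim\emptyset=-1$, and nonempty families have dimension at least $0$;
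- $\dim\mathcal C\ge j+1$ if, for some $y$, both $\mathcal C^y$ and $\mathcal C\setminus\mathcal C^y$ have dimension at least $j\ge0$.

We put $\dim H=\dim\mathcal L$. For example, complete multipartite graphs have dimension at most $1$, because their maximal independent sets are disjoint.

Our main technical result makes no assumption on $G$.

**Theorem 1.6.** *For fixed $d\ge0$ and $\varepsilon\in(0,1]$, there are a constant $K=2^{2^{O(d)}/\varepsilon}$ and a deterministic polynomial-time algorithm with the following property. Given $(G,H)$ with $\dim H\le d$, it outputs polynomially many list assignments $\Lambda$. In each of them, $\Lambda(v)$ is a nonempty list of at most $K$ independent sets fitting $v$. For at least one of them, some labeling with $f(v)\in\Lambda(v)$ for all $v$ costs at most $(1+\varepsilon)\mathrm{OPT}$.*

In particular, graphs of treewidth $\tau$ admit a $(1+\varepsilon)$-approximation in time $2^{O_{d,\varepsilon}(\tau)}$ times a polynomial.

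To prove the theorem, we first suppose that every vertex has a probability distribution on $\mathcal L$. We group the labels at each vertex into a constant number of classes, and give each class one representative. The grouping must change very slowly from vertex to vertex. The usual correlated rounding [15] loses a constant factor, whereas we can afford only an $\varepsilon$ fraction of the fractional cost.

Our classes come from the mistake tree of Littlestone's learning algorithm. Distinct classes at one depth overlap only inside deeper classes, which we remove first. We then select classes using a threshold that is uniform on a logarithmic scale. Grouping by homogeneous classes is related to the stable regularity lemma [18] and to globally stable learning [6]. Finally, a minimax argument removes the need to know the distributions.

We combine the lists with the following cut version of Theorem 1.2.

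**Lemma 1.7.** *Let $G$ be connected and $K_h$-minor-free, with positive weights, and let $\varepsilon\in(0,1]$. In polynomial time we can compute weighted graphs $(G_j,w_j)$ on $V(G)$, with tree decompositions of width $O(h^3\varepsilon^{-1}\log n)$, such that every labeling $f$ satisfies*
$$w(f)\le\min_j w_j(f)\le(1+\varepsilon)w(f).$$

The logarithmic width is Le's bound, and the passage to cuts is due to Räcke and to Andersen and Feige. We need a deterministic construction without additional vertices, so Appendix A gives a direct proof.

#### Combinatorial Results

The next two lemmas connect the dimension to forbidden patterns.

**Lemma 1.8.** *For every $p$ there is a $d$ such that every graph $H$ with $\dim H>d$ contains an induced $M_p$, $B_p$, or $\Theta_p$.*

**Lemma 1.9.** *Every graph is a projection of a matching, and $\Theta_p$ is a projection of $B_{2p}$.*

#### Complexity Results

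The lower bound is a variant of the reduction in [14].

**Lemma 1.10.** *Multicut is APX-hard on unweighted trees when the demand graph is a matching.*

### 1.3 Proof of Main Results

**Proof of Theorem 1.3.** Delete the edges of weight zero. Since $\mathcal H$ is hereditary, we may treat each component separately, so assume that $G$ is connected.

For item 1, Lemma 1.8 bounds $\dim H$ by a constant $d$. Apply Theorem 1.6 and Lemma 1.7, both with $\varepsilon/3$. For each list assignment and each $G_j$, find a labeling from the lists that minimizes $w_j$. Standard dynamic programming does this in time
$$K^{O(h^3\varepsilon^{-1}\log n)}n^{O(1)}=n^{2^{O(d)}h^3/\varepsilon^2}.$$
All these labelings are feasible. The cheapest of them in $G$ costs at most $(1+\varepsilon/3)^2\,\mathrm{OPT}\le(1+\varepsilon)\mathrm{OPT}$.

For item 2, run the same dynamic program with the lists of all maximal independent sets that fit. By Theorem 1.1, these have size $n^{O(p)}$. Item 3 is Lemma 1.10. ∎

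**Proof of Corollary 1.4.** An edge-stable class omits $B_p$ and $\Theta_p$ for all large $p$. Apply items 1 and 3 of Theorem 1.3. ∎

**Proof of Corollary 1.5.** If $\mathcal H$ omits a threshold graph, then it omits some $\Theta_p$. By Lemma 1.9 it also omits a half graph and a matching, and hence all larger ones. So item 1 applies. If $\mathcal H$ omits any graph, then it omits a matching, and item 2 applies. ∎

## 2 Algorithmic Results

In this section we prove Theorem 1.6. We fix $d$ and assume $\dim H\le d$.

### 2.1 Prerequisites

An induced matching with $p$ edges forces $\dim H\ge p$, since every choice of one end per edge extends to a maximal independent set. Theorem 1.1 therefore lets us list $\mathcal L$ in polynomial time. The dimension of any subfamily can be computed in polynomial time by following its definition to depth $d+1$.

For nonempty $\mathcal C\subseteq\mathcal L$, define
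$$M(\mathcal C)=\{y\in T:\dim\mathcal C^y=\dim\mathcal C\}.$$
Let $\mathcal C[y]$ consist of the sets in $\mathcal C$ that disagree with $M(\mathcal C)$ on the membership of $y$. We use three facts.

- We have $\dim\mathcal C[y]<\dim\mathcal C$. For $y\notin M(\mathcal C)$ this is the definition of $M(\mathcal C)$. For $y\in M(\mathcal C)$ it holds because the two sides of a split cannot both have full dimension.
- The set $M(\mathcal C)$ is independent in $H$. If $y,y'\in M(\mathcal C)$ were adjacent, then $\mathcal C^{y'}\subseteq\mathcal C[y]$, contradicting the first fact.
- If all sets in $\mathcal C$ agree on $y$, then $M(\mathcal C)$ agrees with them.

The only *cell of depth* $0$ is $\mathcal L$. The *cells of depth* $i+1$ are the nonempty families $\mathcal C[y]$, where $\mathcal C$ is a cell of depth $i$ and $y\in T$. There are no cells of depth $d+1$, so there are polynomially many cells. A cell of depth $i$ consists of all members of $\mathcal L$ with prescribed membership on at most $i$ terminals.

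**Lemma 2.1.** *Let $\mathcal C,\mathcal C'$ be cells of depth $i$.*

1. *If $M(\mathcal C)\ne M(\mathcal C')$, then $\mathcal C\cap\mathcal C'$ is covered by at most two cells of depth $i+1$.*
2. *If $M(\mathcal C)=M(\mathcal C')$, then $\mathcal C'\setminus\mathcal C$ is covered by at most $i$ cells of depth $i+1$.*
3. *If $y\notin M(\mathcal C)$, then $\mathcal C^y$ is empty or a cell of depth $i+1$.*

*Proof.* For item 1, choose $y$ on which $M(\mathcal C)$ and $M(\mathcal C')$ differ. Every set disagrees with one of them on $y$, so $\mathcal C\cap\mathcal C'\subseteq\mathcal C[y]\cup\mathcal C'[y]$.

For item 2, a set $F\in\mathcal C'\setminus\mathcal C$ violates one of the at most $i$ conditions defining $\mathcal C$, say the condition on $y$. The set $M(\mathcal C)=M(\mathcal C')$ satisfies that condition, so $F\in\mathcal C'[y]$.

In item 3, we have $\mathcal C^y=\mathcal C[y]$. ∎

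For each depth $i$, fix a family $\mathcal R_i$ of *representatives*. It contains exactly one cell of depth $i$ for each value that $M$ takes at that depth.

### 2.2 Grouping the Labels

A *fractional labeling* $x$ gives each vertex $v$ a probability distribution $x_v$ on the members of $\mathcal L$ that fit $v$. A *grouping* $\varphi$ gives each vertex $v$ a map $\varphi_v$ on all of $\mathcal L$. Each value of $\varphi_v$ is an independent set or the symbol $\bot$.

**Lemma 2.2.** *Let $\delta\in(0,1]$. There is $K=2^{2^{O(d)}/\delta}$ such that every fractional labeling $x$ admits a random grouping $\varphi$ with the following properties.*

1. *Each $\varphi_v$ always takes at most $K-1$ values other than $\bot$, and all of them fit $v$.*
2. *We always have $x_v(\varphi_v^{-1}(\bot))\le\delta$.*
3. *For all vertices $u,v$,*
$$\mathbb E\sum_{F:\ \varphi_u(F)\ne\varphi_v(F)}\min\{x_u(F),x_v(F)\}\ \le\ \delta\,\|x_u-x_v\|_1 .$$

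*For fixed $d$ and $\delta$, all possible outcomes can be listed in polynomial time.*

*Proof.* Set $\eta=\delta/(4d+4)$ and $b_0=\delta/4$. For $i=0,\dots,d$, set
$$a_i=b_i\,2^{-\lceil2/\eta\rceil-1},\qquad b_{i+1}=\frac{\eta\,a_i^4}{64(d+1)}.$$
Then $\ln(b_i/2a_i)\ge1/\eta$ and $\log(1/a_d)=2^{O(d)}/\delta$.

Choose $\alpha_i$ uniformly in $[a_i,2a_i]$. Choose $\beta_i\in[2a_i,b_i]$ so that $\ln\beta_i$ is uniform. These $2d+2$ thresholds are independent, and all vertices use the same ones.

**Construction.** At a vertex $v$, call $F\in\mathcal L$ *open* as long as $\varphi_v(F)$ is undefined. The *mass* of a family is the total $x_v$-probability of its open members. We perform stages $i=d,d-1,\dots,0$, each with two steps.

- **Step A.** The *candidates* are the cells of $\mathcal R_i$ with mass at least $\alpha_i$. Map every open set lying in two or more candidates to $\bot$.
- **Step B.** *Select* the cells of $\mathcal R_i$ whose mass is still at least $\beta_i$. For each selected $\mathcal C$, map its open members to $M(\mathcal C)$.

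Selected cells are candidates, so they share no open member, and Step B is well defined. After stage $0$, map all remaining open sets to $\bot$.

Each step depends only on the position of its threshold among polynomially many masses. There are constantly many steps, so all outcomes can be listed in polynomial time.

**An invariant.** We claim:
$$\text{before stage } i,\text{ every cell of depth } i+1\text{ has mass at most }2b_{i+1}.\tag{1}$$
This is vacuous for $i=d$. After stage $i$, every cell of $\mathcal R_i$ has mass below $b_i$. By Lemma 2.1(2), every other cell of depth $i$ then has mass at most $b_i+2d\,b_{i+1}\le2b_i$. This proves (1) by induction.

Call a cell of $\mathcal R_i$ *large* if its mass at the start of stage $i$ is at least $a_i$. By (1) and Lemma 2.1(1), two cells of $\mathcal R_i$ intersect in mass at most $4b_{i+1}$.

There are at most $2/a_i$ large cells. Otherwise, some $q=\lceil2/a_i\rceil\le3/a_i$ of them would have a union of mass at least
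$$qa_i-\binom q2\,4b_{i+1}\ \ge\ 2-\frac{18b_{i+1}}{a_i^2}\ >\ 1 .$$
Summing over pairs of large cells, we obtain:
$$\text{Step A of stage } i\text{ removes mass at most }8b_{i+1}/a_i^2.\tag{2}$$

**Properties 1 and 2.** Each selected cell removes mass at least $2a_d$. Hence we may take $K=1+\lceil1/(2a_d)\rceil$.

Suppose that $v$ is a terminal and that a cell $\mathcal C$ selected at stage $i$ has $v\notin M(\mathcal C)$. Every set in the support of $x_v$ contains $v$, so $\mathcal C$ and $\mathcal C^v$ have the same mass. By Lemma 2.1(3) and (1), this mass is at most $2b_{i+1}<\beta_i$, a contradiction. Thus $M(\mathcal C)$ fits $v$.

By (2), all the Steps A together send mass at most $\eta/8$ to $\bot$. The mass remaining after stage $0$ is below $b_0$, since $\mathcal R_0=\{\mathcal L\}$. Property 2 follows.

**Property 3.** Fix $u$ and $v$, and consider one step. Let $z_u$ and $z_v$ be the restrictions of $x_u$ and $x_v$ to the sets open at the respective vertex just before the step. Put $D=\|z_u-z_v\|_1$.

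A set *diverges* in this step if it is open at both vertices before the step and is treated differently at the two vertices. Let $L$ be the sum of $\min\{x_u(F),x_v(F)\}$ over the diverging sets. We show that, conditional on all earlier steps,
$$\mathbb E[L]\le\eta D.\tag{3}$$

Consider Step A. Nothing diverges if $u$ and $v$ have the same candidates. A cell is a candidate at exactly one of them only if it is large at one of them and $\alpha_i$ lies between its two masses. At most $4/a_i$ cells are large at $u$ or $v$, and the two masses of each differ by at most $D$. So the candidates differ with probability at most $4D/a_i^2$. By (2), we always have $L\le16b_{i+1}/a_i^2$. Therefore
$$\mathbb E[L]\le\frac{64b_{i+1}}{a_i^4}\,D\le\eta D .$$

Consider Step B. Every diverging set belongs to a cell selected at exactly one of the two vertices. Suppose that $\mathcal C$ has masses $m_u>m_v$. It can be selected only at $u$ only if $m_u\ge2a_i$, and this event has probability at most $\eta\ln(m_u/m_v)$. In that event, $\mathcal C$ contributes at most $m_v$ to $L$. Its expected contribution is therefore at most
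$$\eta\,m_v\ln(m_u/m_v)\ \le\ \eta(m_u-m_v)\ \le\ \eta\sum_{F\in\mathcal C}\bigl(z_u(F)-z_v(F)\bigr)^+,$$
where the first expression is read as $0$ if $m_v=0$.

The cells with $m_u\ge2a_i$ are candidates at $u$. After Step A, each set open at $u$ belongs to at most one of them. Summing over these cells gives at most $\eta\|(z_u-z_v)^+\|_1$. Adding the symmetric bound proves (3).

A step increases $D$ by at most $L$. Indeed, the contribution of a set to $D$ can grow only if it is open at both vertices and is removed at exactly one. It then grows by at most $\min\{x_u(F),x_v(F)\}$.

Thus the expectation of $D$ after $s$ steps is at most $(1+\eta)^s\|x_u-x_v\|_1$. Every set with $\varphi_u(F)\ne\varphi_v(F)$ diverges in some step. By (3), the expectation in property 3 is at most
$$\bigl((1+\eta)^{2d+2}-1\bigr)\|x_u-x_v\|_1\le(e^{\delta/2}-1)\|x_u-x_v\|_1\le\delta\|x_u-x_v\|_1 .\qquad∎$$

### 2.3 Finding the Lists

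Lemma 2.2 produces a grouping for a given fractional labeling. We need one that works for an unknown optimum. We find it by playing the lemma against projected gradient ascent [22].

**Proof of Theorem 1.6.** We may assume that $G$ is simple. Put $\delta=\varepsilon/8$. Use Theorem 1.1 to compute a feasible labeling $g$ of cost $\gamma\le2\,\mathrm{OPT}$. If $\gamma=0$, we are done.

Reduce every weight above $3\gamma$ to $3\gamma$. This does not affect any labeling whose new cost is below $3\gamma$. Let $\mu(v)$ be the weight of the edges at $v$ that are cut by $g$, so that $\sum_v\mu(v)=2\gamma$.

For a grouping $\varphi$ and a fractional labeling $x$, define
$$
\begin{aligned}
\Psi_\varphi(x)={}&\sum_{uv\in E(G)}w(uv)\Biggl(\sum_{F:\ \varphi_u(F)\ne\varphi_v(F)}\min\{x_u(F),x_v(F)\}-\delta\|x_u-x_v\|_1\Biggr)\\
&+\sum_v\mu(v)\,x_v(\varphi_v^{-1}(\bot)).
\end{aligned}
$$
This function is concave in $x$. Choosing supergradients term by term gives vectors of Euclidean norm at most $\Gamma=7|\mathcal L|n^2\gamma$.

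For every $x$, the random grouping of Lemma 2.2 has $\mathbb E\,\Psi_\varphi(x)\le2\delta\gamma$. By listing its outcomes, we find a grouping that satisfies property 1 and has $\Psi_\varphi(x)\le2\delta\gamma$.

Set $s=\delta\gamma/\Gamma^2$ and $N=\lceil2n\Gamma^2/(\delta\gamma)^2\rceil$, and start from any integral fractional labeling $x^1$. For $j=1,\dots,N$, do the following.

1. Find such a grouping $\varphi^j$ for $x^j$, and write $\Psi_j=\Psi_{\varphi^j}$.
2. Output the lists $\Lambda_j(v)=\{g(v)\}\cup\bigl(\varphi^j_v(\mathcal L)\setminus\{\bot\}\bigr)$.
3. Take a supergradient $\nabla_j$ of $\Psi_j$ at $x^j$. Let $x^{j+1}$ be the Euclidean projection of $x^j+s\nabla_j$ onto the set of fractional labelings.

The number $N$ is polynomial. The set of fractional labelings is a product of simplices. Projecting onto a simplex multiplies a common denominator by at most $|\mathcal L|$, so all numbers have polynomial length. The lists have size at most $K$, and their members fit.

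Let $f$ be an optimal feasible labeling with values in $\mathcal L$, and let $x^*$ be the corresponding integral fractional labeling. Projection does not increase the distance to $x^*$. Together with concavity, this gives
$$\|x^{j+1}-x^*\|_2^2\le\|x^j-x^*\|_2^2-2s\bigl(\Psi_j(x^*)-\Psi_j(x^j)\bigr)+s^2\Gamma^2 .$$
Summing over $j$ and using $\|x^1-x^*\|_2^2\le2n$, we obtain
$$\sum_{j=1}^N\bigl(\Psi_j(x^*)-\Psi_j(x^j)\bigr)\le\frac ns+\frac{Ns\Gamma^2}{2}\le N\delta\gamma .$$
Hence $\Psi_j(x^*)\le3\delta\gamma$ for some $j$.

For this $j$, put $f'(v)=\varphi^j_v(f(v))$ unless this value is $\bot$, in which case put $f'(v)=g(v)$. Then $f'(v)\in\Lambda_j(v)$.

Suppose that $f'$ cuts an edge $uv$ with $f(u)=f(v)=F$. Either $\varphi^j_u(F)\ne\varphi^j_v(F)$, or both values are $\bot$ and $g$ cuts $uv$. Both cases are counted by the positive terms of $\Psi_j(x^*)$. Its negative terms sum to $-2\delta\,\mathrm{OPT}$. Consequently,
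$$w(f')\le\mathrm{OPT}+\Psi_j(x^*)+2\delta\,\mathrm{OPT}\le(1+8\delta)\mathrm{OPT}=(1+\varepsilon)\mathrm{OPT}.$$
This is below $3\gamma$, so the bound also holds for the original weights. ∎

## 3 Combinatorial Results

We use the following theorem of Shelah, in the form given in [1].

**Theorem 3.1.** *For every $m$, every set family of sufficiently large Littlestone dimension has members $I_1,\dots,I_m$ and points $x_1,\dots,x_m$ such that $x_i\in I_j$ exactly when $i\le j$.*

**Proof of Lemma 1.8.** Apply Theorem 3.1 to $\mathcal L$, with $m$ large in terms of $p$. The set $X=\{x_1,\dots,x_m\}$ lies in $I_m$, so it is independent.

For $j<i$, the maximality of $I_j$ gives a neighbor $y_{j,i}\in I_j$ of $x_i$. This vertex is outside $X$ and is not adjacent to $x_1,\dots,x_j$.

Color each triple $i<j<k$ by two bits. The first records whether $y_{i,k}$ is adjacent to $x_j$, and the second whether $y_{i,j}$ is adjacent to $x_k$. By Ramsey's theorem, we may pass to a large subsequence on which the color is constant. Renumber it as $1,\dots,m$.

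If both bits are zero, then $y_{1,i}$ is adjacent to no vertex among $x_2,\dots,x_m$ except $x_i$. All vertices $y_{1,i}$ lie in $I_1$. Hence the edges $x_iy_{1,i}$ with $i\ge2$ form an induced matching.

Otherwise, for $j<m$, put $b_j=y_{j,m}$ if the first bit is one, and $b_j=y_{j,j+1}$ if it is not. In both cases, $b_j$ is adjacent to $x_i$ exactly when $i>j$. With $a_i=x_{i+1}$, the pair $a_ib_j$ is an edge exactly when $i\ge j$.

A second application of Ramsey's theorem gives $p$ indices whose vertices $b_j$ form an independent set or a clique. These indices yield $B_p$ or $\Theta_p$. ∎

**Proof of Lemma 1.9.** Given a graph without isolated vertices, take one matching edge for each of its edges, and identify the ends that represent the same vertex. Every graph is an induced subgraph of a graph without isolated vertices, so the first statement follows.

In $B_{2p}$, delete all $b_j$ with $j$ odd. For each $j\le p$, identify the nonadjacent vertices $a_{2j-1}$ and $b_{2j}$. The identified vertices form a clique, since $a_{2k-1}b_{2j}$ is an edge whenever $j<k$. The vertex $a_{2i}$ is adjacent to the $j$th of them exactly when $i\ge j$. The result is $\Theta_p$. ∎

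## 4 Lower Bounds

**Proof of Lemma 1.10.** We reduce from Vertex Cover, which is APX-hard [20]. Given a graph $J$, join a new root to every vertex of $J$. For every edge $e=uv$ of $J$, attach a leaf $u_e$ to $u$ and a leaf $v_e$ to $v$, and add the demand $u_ev_e$. This gives a tree, and the demands form a matching.

In a multicut, any leaf edge $uu_e$ can be replaced by the edge from $u$ to the root. A set of root edges is a multicut exactly when the corresponding vertices cover $J$. So the optima agree, and solutions can be converted without loss. ∎

## A Logarithmic Treewidth Preserves Cuts

This appendix proves Lemma 1.7. The separator argument adapts that of Alon, Seymour, and Thomas [2]. The recursion follows the outline of [10, 7], and the last step is the duality of [21, 3].

### A.1 A Separator with Portals

Let $G$ be connected and $K_h$-minor-free, with weights $w\ge0$ and lengths $\ell>0$. Put $W=\sum_ew(e)\ell(e)$. The *price* of an edge set $F$ with respect to a vertex set $Z$ is
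$$\sum_{e\in F}w(e)\operatorname{dist}(e,Z),$$
where the distance is measured from the nearer end of $e$. We call the vertices of $Z$ *portals*.

**Lemma A.1.** *Given a probability measure $\nu$ on $V(G)$ and an integer $r\ge2$, we can find in polynomial time a nonempty set $Z$ of at most $18h^2r$ vertices and an edge set $F$ of price at most $54hW/r$ such that every component of $G-Z-F$ has measure at most $1/2$.*

*Proof.* Put $m=1/(hr^2)$ and
$$\omega(v)=\nu(v)+W^{-1}\sum_{e\ni v}w(e)\ell(e),$$
omitting the second term if $W=0$. Then $\omega(V(G))\le3$. Call a set *heavy* if its $\nu$-measure exceeds $1/2$.

Fix a heavy connected set $C$. In the next two claims, distances and edge boundaries $\partial$ refer to $G[C]$. These distances are at least those in $G$.

Let $\rho(x)$ be the least radius for which the closed ball around $x$ has $\omega$-weight greater than $m$. A *hop* is a pair $x,y$ that is adjacent or satisfies $\operatorname{dist}(x,y)\le\max\{\rho(x),\rho(y)\}$. Each random threshold below has polynomially many outcomes, so we can choose the best one.

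**Claim 1.** *Every hop $xy$ lies in a connected set $X$ such that $\omega(X\setminus\{x,y\})\le m$ and $\partial X$ has price at most $2mW$ with respect to $\{x,y\}$.*

For an edge, take $X=\{x,y\}$. Otherwise, assume $D=\operatorname{dist}(x,y)\le\rho(x)$. The open ball $U$ of radius $D$ around $x$ has $\omega(U)\le m$. For uniform $s\in(0,1)$, let
$$X=\{z:\operatorname{dist}(x,z)+s\operatorname{dist}(z,y)\le D\}.$$
This set contains $x$ and $y$ and lies in $U\cup\{y\}$. It is connected, because moving from a member toward $x$ along a shortest path preserves the inequality.

For $z\ne y$, put $\sigma(z)=(D-\operatorname{dist}(x,z))/\operatorname{dist}(z,y)$. Then $|\sigma(z)|\le1$, and $z\in X$ exactly when $s\le\sigma(z)$.

Edges at $y$ have price zero. Any other edge $uv$ with $\sigma(u)\ge\sigma(v)$ is cut with probability at most $\sigma(u)-\sigma(v)$, and only if $u\in U$. Moreover,
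$$
\begin{aligned}
(\sigma(u)-\sigma(v))\operatorname{dist}(u,y)
&=\operatorname{dist}(x,v)-\operatorname{dist}(x,u)+\sigma(v)\bigl(\operatorname{dist}(v,y)-\operatorname{dist}(u,y)\bigr)\\
&\le2\ell(uv).
\end{aligned}
$$
The expected price is therefore at most $2W\omega(U)\le2mW$.

**Claim 2.** *Every nonempty $A\subseteq C$ lies in a set $S$, all of whose vertices are within $r$ hops of $A$, such that $\partial S$ has price at most $27W/r$ with respect to some set of at most $9hr$ portals.*

Let $L_i$ be the set of vertices at hop distance $i$ from $A$, with $L_{-1}=\emptyset$. Choose $0\le i<r$ with $\omega(L_{i-1}\cup L_i\cup L_{i+1})\le9/r$.

Scan $L_i$ in nondecreasing order of $\rho$. Make $x$ a portal if its closed ball of radius $\rho(x)$ is disjoint from those of the earlier portals. These balls lie in the three layers, and each has $\omega$-weight above $m$. So there are at most $9/(rm)=9hr$ portals. Every $x\in L_i$ is within distance $2\rho(x)$ of a portal.

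For uniform $\theta\in[0,1]$, let $S$ consist of $L_0,\dots,L_i$ and the closed balls of radius $\theta\rho(x)$ around all $x\in L_i$. Then $S\subseteq L_0\cup\dots\cup L_{i+1}$.

Consider an edge $uv$ that can be cut with $u\in S$. Then $u\in L_i\cup L_{i+1}$. Let $x\in L_i$ be a center whose ball reaches $u$ for the smallest $\theta$. The vertex $u$ is within distance $3\rho(x)$ of a portal. If $\rho(x)=0$, the edge has price zero. Otherwise it is cut with probability at most $\ell(uv)/\rho(x)$. The expected price is thus at most $3W\cdot9/r$.

**Building the separator.** We maintain a heavy connected set $C$ and disjoint, pairwise adjacent, connected sets $Y_1,\dots,Y_k$ outside $C$, with the following properties.

- Each $Y_i$ is adjacent to $C$, and together they contain all neighbors of $C$.
- The edges between $Y_i$ and $C$ have price at most $27W/r$ with respect to a stored set of at most $9hr$ portals.

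Since $G$ is $K_h$-minor-free, $k\le h-2$. We start with $C=V(G)$ and $k=0$. Whenever $C$ shrinks, we discard the sets $Y_i$ that are no longer adjacent to it. Let $A_i$ be the set of neighbors of $Y_i$ in $C$.

*Case 1: some vertex of $C$ is within $r$ hops of every $A_i$.* Let $Y$ be the union of this vertex and the sets from Claim 1 along the at most $hr$ hops involved. Use this vertex and the ends of the hops as portals; there are at most $hr$ of them. The set $Y$ is connected and meets every $A_i$. Its boundary in $G[C]$ has price at most $2W/r$, and its non-portal vertices have measure at most $1/r\le1/2$.

If $G[C]-Y$ has a heavy component, make that component the new $C$ and add $Y$ to the collection. Otherwise, stop.

*Case 2: there is no such vertex.* Apply Claim 2 to each $A_i$. The resulting sets $S_i$ have empty intersection. If deleting all the boundaries $\partial S_i$ from $G[C]$ leaves no heavy component, stop.

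Otherwise, the heavy component avoids some $S_j$. Let $C'$ be the component of $G[C]-S_j$ containing it. Enlarge $Y_j$ to its component in $G[Y_j\cup(C\setminus C')]$, and remove the absorbed vertices from $C$.

The new $C$ is smaller, since $A_j$ was absorbed. It is heavy and connected, since it consists of $C'$ and components of $G[C\setminus C']$, each adjacent to $C'$. All edges between the new $Y_j$ and the new $C$ belong to $\partial S_j$, so we store the portals of $S_j$ for $Y_j$.

The process stops within $n$ iterations. Let $F$ consist of the edges leaving $C$ and the boundaries considered in the last iteration. Let $Z$ consist of the corresponding portals. This uses at most $2h$ portal sets, which gives both bounds. No component of $G-Z-F$ is heavy, because $V(G)\setminus C$ is not heavy and we stopped. If $Z$ is empty, add any vertex. ∎

### A.2 Rerouting the Edges

**Lemma A.2.** *Let $G$ be connected and $K_h$-minor-free with weights $w$. Let $\ell$ be a metric on $V(G)$, and let $\eta\in(0,1]$. In polynomial time we can find a graph $G'$ on $V(G)$, a tree decomposition of $G'$ of width $O(h^3\eta^{-1}\log n)$, and for each $e\in E(G)$ a path $P_e$ in $G'$ joining its ends, such that*
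$$\sum_ew(e)\ell(P_e)\le(1+\eta)\sum_ew(e)\ell(e).$$

*Proof.* Put $r=\lceil432h(1+\log_2n)/\eta\rceil$ and $p=36h^2r$. In every graph below, an edge $uv$ has length $\ell(u,v)$.

A recursive call receives a connected weighted minor $J$ of $G$ with $V(J)\subseteq V(G)$, and a set $Q\subseteq V(J)$ with $|Q|\le2p$. It returns a decomposition whose root bag contains $Q$. We begin with $J=G$ and $Q=\emptyset$. If $V(J)=Q$, we return $J$ with a single bag.

Otherwise, let $W$ be the total weighted length of $J$. Apply Lemma A.1 with the uniform measure on $V(J)\setminus Q$. If $Q\ne\emptyset$, apply it also with the uniform measure on $Q$. Taking unions gives a set $Z$ with $|Z|\le p$ and an edge set $F$ of price at most $108hW/r$.

Let $C_1,C_2,\dots$ be the components of $J-Z-F$, and put $C_0=\emptyset$. Fix a shortest-path forest rooted at $Z$. Let $\pi_i(v)$ be the first vertex of $C_i\cup Z$ on the forest path from $v$ to its root. The fibers of $\pi_i$ are connected. Contracting them gives a connected minor $J_i$ on $C_i\cup Z$.

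An edge with both ends in some $C_i\cup Z$ is assigned to one such $J_i$. Every other edge $e=uv$ belongs to $F$ and has $u\in C_i$, $v\in C_j$ with $i\ne j$. Assume that $u$ is the end nearer to $Z$, and let $P$ be its forest path to a root $z$. Replace $e$ by two walks:

- the image of $P$ under $\pi_i$, which joins $u$ to $z$ in $J_i$;
- the image under $\pi_j$ of the walk from $z$ back along $P$ and then along $e$, which joins $z$ to $v$ in $J_j$.

Each image visits a subsequence of the original walk. By the triangle inequality, their total length is at most $\ell(e)+2\operatorname{dist}(e,Z)$.

Give each edge of each $J_i$ the total weight routed over it. The weighted lengths of all the $J_i$ sum to at most $(1+216h/r)W$.

Recurse on $J_i$ with $Q_i=Z\cup(Q\cap C_i)$, which has size at most $2p$. Take the union of the returned graphs, and attach their decompositions to a new root bag $Q\cup Z$. This is a tree decomposition with bags of size at most $3p$, since different $J_i$ meet only in $Z$. Compose the walks and shorten them to paths.

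The number of vertices outside the prescribed set at least halves in each call. So there are at most $1+\log_2n$ levels of splitting. On each level, these vertex sets are disjoint, so the number of calls is polynomial. The total weighted length grows by a factor of at most
$$(1+216h/r)^{1+\log_2n}\le e^{\eta/2}\le1+\eta .\qquad∎$$

### A.3 From Lengths to Cuts

**Proof of Lemma 1.7.** Put $\eta=\varepsilon/5$ and $E=E(G)$, and start with $y_e=1$ for all $e\in E$.

In round $j$, give each edge the length $y_e/w(e)$, and apply Lemma A.2 to the resulting shortest-path metric. Call the returned graph $G_j$. Give each of its edges the total weight of the edges $e$ whose paths $P_e$ use it. This defines $w_j$.

Route every edge of $G_j$ back along a shortest path in $G$. Let $\kappa_j(e)\,w(e)$ be the total $w_j$-weight routed over $e$. If the ends of a path have different labels, then some edge of the path is cut. Applying this in both directions, every labeling $f$ satisfies
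$$w(f)\le w_j(f)\le\sum_{e\text{ cut by }f}\kappa_j(e)\,w(e).\tag{4}$$
Lemma A.2 also gives $\sum_ey_e\kappa_j(e)\le(1+\eta)\sum_ey_e$.

Put $\lambda_j=1/\max\{1,\max_e\kappa_j(e)\}$, and multiply each $y_e$ by $1+\eta\lambda_j\kappa_j(e)$. Stop as soon as $S=\sum_j\lambda_j$ reaches $\eta^{-2}\ln(2|E|)$. At the end, for every edge $e$,
$$(1+\eta)^{\sum_j\lambda_j\kappa_j(e)}\le y_e\le|E|\exp\bigl(\eta(1+\eta)S\bigr).$$
Using $\ln(1+\eta)\ge\eta/(1+\eta)$, we obtain
$$\frac1S\sum_j\lambda_j\kappa_j(e)\le(1+2\eta)(1+\eta)\le1+\varepsilon .$$

Each round adds $1$ to $S$ or to one of the $|E|$ sums $\sum_j\lambda_j\kappa_j(e)$. Hence the number of rounds is polynomial. Averaging (4) with the coefficients $\lambda_j/S$ proves the lemma. ∎
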